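\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Bohr}{Bohr}

\begin{document}

\title[Freiman--Bilu and Bogolyubov]{Entropy, Bohr Sets and the Freiman--Bilu Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the progression in the Freiman--Bilu theorem can be chosen so that a near-polynomial proportion of it is a progression lying in a bounded sumset of the original set.

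Specifically, let $\varepsilon>0$ and let $A$ be a finite subset of a torsion-free abelian group with $|A+A|\leq K|A|$. There is a progression $P$ of dimension at most $\lfloor\log_2K+\varepsilon\rfloor$ and size at most $|A|$, and a progression $Q\subseteq P\cap(kA-kA)$ with $k=O(1/\varepsilon)$, such that $\exp(O_\varepsilon(\log^{1+\varepsilon}2K))$ translates of $Q$ cover $A$. The main ingredient is a Bogolyubov lemma with almost linear rank in an arbitrary finite abelian group.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite non-empty subset of a torsion-free abelian group, and let $\sigma[A]:=|A+A|/|A|$ be its doubling constant. Freiman's theorem \cite{freiman} says that if $\sigma[A]$ is bounded then $A$ is controlled by a progression. One would like to know the dimension of this progression, the number of its translates needed to cover $A$, and whether it can be found inside a sumset $kA-kA$ with $k$ small.

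\begin{definition}[Progressions]
Write $[L]:=\{0,\dots,L-1\}$. A \emph{progression} of dimension $r$ is a set
\[ P=x_0+[L_1]\cdot x_1+\dots+[L_r]\cdot x_r, \]
and $\size(P):=L_1\cdots L_r$. It is \emph{proper} if $|P|=\size(P)$. A point is a progression of dimension $0$.
\end{definition}

The correct dimension was found by Freiman and Bilu \cite{bilu}. Green and Tao gave their theorem the following quantitative form.

\begin{proposition}[Green--Tao \cite{gt}]\label{gt-thm}
Suppose that $|A|\geq2$, $\sigma[A]=K$ and $\varepsilon\in(0,1]$. There is a progression of dimension at most $\lfloor\log_2K+\varepsilon\rfloor$ and size at most $|A|$, of which $\exp(CK^3\log^3K)/\varepsilon^{CK}$ translates suffice to cover $A$.
\end{proposition}

Much more precise results are known when $A$ is non-degenerate \cite{vhk}. For general $A$, Raghavan \cite{raghavan} has obtained a covering by $K^{O(\log\log K)}$ translates of a convex progression of dimension $O(\log K\log\log K)$ and size at most $K^{O(\log\log K)}|A|$. As he points out, his method does not directly place a large progression in any iterated sumset of $A$.

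Results which do so are known as Bogolyubov--Ruzsa lemmas, and the bounds in them are considerably weaker. Using the almost-periodicity method of Croot and Sisask \cite{cs}, Sanders \cite{sanders} showed that $2A-2A$ contains a progression of dimension $O(\log^4K)$ and cardinality at least $\exp(-\log^{4+o(1)}K)|A|$. Fei \cite{fei} and Hosseini, Kelley and Lovett \cite{hkl} have recently lowered the exponent in the underlying Bogolyubov lemma from $4$ to $3$. In $\F_2^n$ the exponent $2$ can be reached with more summands \cite{hkl,prs}. The polynomial Bogolyubov conjecture predicts the exponent $1$. For sets of integers we know of no earlier result with a bounded number of summands and an exponent below $2$.

Our main result keeps the dimension and size in Proposition \ref{gt-thm}, and adds a conclusion of Bogolyubov--Ruzsa type with exponent arbitrarily close to $1$.

\begin{theorem}\label{mainthm}
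Let $k\geq2$ be an integer and let $\varepsilon\in(0,1]$. Let $A$ be a finite non-empty subset of a torsion-free abelian group with $\sigma[A]\leq K$. Then there are a progression $P$ of dimension at most $\lfloor\log_2K+\varepsilon\rfloor$ and size at most $|A|$, and a proper progression
\[ Q\subseteq P\cap(kA-kA) \]
of dimension at most $C_{k,\varepsilon}(\log2K)^{\frac{k}{k-1}+\varepsilon}$, such that $A$ is covered by at most
\[ \exp\big(C_{k,\varepsilon}(\log2K)^{\frac{k+1}{k-1}+\varepsilon}\big) \]
translates of $Q$, and hence of $P$.
\end{theorem}

The essential new point is the inclusion $Q\subseteq kA-kA$. It comes from the following result, in which the bounds do not depend on the group.

\begin{theorem}[Bogolyubov's lemma with almost linear rank]\label{bohrthm}
Let $k\geq2$ and $\varepsilon>0$. Let $A$ be a subset of a finite abelian group $G$ with $|A|\geq e^{-d}|G|$, where $d\geq d_0(k,\varepsilon)$. Then $kA-kA$ contains a Bohr set of rank at most $d^{\frac k{k-1}+\varepsilon}$ and radius at least $\exp(-d^{\frac1{k-1}+\varepsilon})$.
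\end{theorem}

\begin{remark}
Lovett and Regev \cite{lr} showed that $K^{c\log\log K}$ translates can be necessary for progressions of dimension $O(\log K)$ and size at most $|A|$. Thus the limiting exponent $1$ in Theorem \ref{mainthm} cannot be lowered, or even attained. The exponent $k/(k-1)$ is optimal for the almost-periodicity statement from which we deduce Theorem \ref{bohrthm}; see Example \ref{sharp-ex}.
\end{remark}

\begin{remark}
We do not prove the polynomial Bogolyubov conjecture: our exponents tend to $1$ only as $k$ grows, and we do not show that $P$ itself lies in $kA-kA$. If one asks only for a covering by convex progressions, Raghavan's bound is smaller than ours. Our constants depend badly on $\varepsilon$, so the comparison with Proposition \ref{gt-thm} is for fixed $\varepsilon$ and large $K$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{bohrthm} has two parts. In Section \ref{sec3} we show that a sum of $d^{\lambda}$ independent dense random variables is almost invariant under a Bohr set of low rank, for any fixed $\lambda>0$. In Section \ref{sec4} we show how to replace one summand by such a long sum. Playing sums against fibres and passing to an entropy minimiser are ideas of Gowers, Green, Manners and Tao \cite{ggmt}, and the same pair of operations occurs in Ar{\i}kan's channel polarisation \cite{arikan}. Lemma \ref{growth} is a dual form of Raghavan's growth argument, and Lemma \ref{copy} is an entropic version of Croot--Sisask resampling. We do not use the main theorems of any of these papers.
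\end{remark}

\section{Some preliminary entropy lemmas}\label{sec2}

In Sections \ref{sec2}--\ref{sec4}, $G$ is a finite abelian group. The number $d$ is sufficiently large in terms of the fixed parameters $k,\varepsilon,\eta,\kappa,\lambda,\beta$, and
\[ \tau:=d^{-30}. \]
We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms.

\begin{definition}[Labelled variables]
A \emph{labelled variable} is a $G$-valued random variable $X$ together with a finite-valued random variable $\omega$, its label. We write $H(X)$ for $H(X|\omega)$. Unless we say otherwise, each occurrence of a letter in an expression denotes an independent copy, and all labels are retained. A non-empty set also denotes a uniform random element of that set. We put
\[ \delta_B(X):=H(X+B)-H(X). \]
\end{definition}

We make constant use of the standard inequalities
\begin{equation}\label{submod}
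0\leq H(X+Y+Z)-H(X+Y)\leq H(X+Z)-H(X).
\end{equation}

It helps to regard $X$ as the \emph{channel} which, on input $u\in G$, outputs $(u+X,\omega)$. Then $\delta_B(X)$ is the mutual information between a uniform input $u\in B$ and the output. Write $X\preceq Y$ if the output of $X$ can be simulated from that of $Y$ by a random procedure not depending on $u$. For instance $X+Y\preceq X$. By data processing,
\begin{equation}\label{dp}
X\preceq Y\quad\Longrightarrow\quad\delta_B(X+B')\leq\delta_B(Y+B')
\end{equation}
for all sets $B,B'$, including $B'=\{0\}$. We identify channels which simulate each other, and call $X$ \emph{symmetric} if $X$ and $-X$ do so.

\begin{definition}[Fibres and localisation]
We write $X\wedge Y$ for the variable $X$, labelled by $X-Y$ and the labels of $X$ and $Y$. Let $X^n:=X\wedge\dots\wedge X$ with $n$ terms, and let $X^0$ be uniform on $G$. We write $Y_B$ for a uniform element $v\in B$, labelled by $v+Y$ and the label of $Y$.
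\end{definition}

Suppressing the old labels, the channel $X\wedge Y$ outputs $(u+X,u+Y)$, and the channel $X+Y_B$ outputs $(u+v+X,v+Y)$. In particular
\begin{equation}\label{unloc}
X-Y\preceq X+Y_B.
\end{equation}
Both operations respect $\preceq$, and they preserve symmetry when $B=-B$. Outputs of different channels are conditionally independent given the input, and so
\begin{equation}\label{wedge}
\delta_B(X\wedge Y\wedge Z)-\delta_B(X\wedge Y)\leq\delta_B(X\wedge Z)-\delta_B(X)\leq\delta_B(Z).
\end{equation}

For a non-empty set $\Gamma$ of $r$ characters, the Bohr set of rank $r$ and radius $\rho$ is
\[ \Bohr(\Gamma,\rho):=\{x\in G:|\gamma(x)-1|\leq\rho\text{ for all }\gamma\in\Gamma\}. \]
We recall some standard facts (see \cite[Section 4.4]{tv} or \cite{ss}). Doubling the radius multiplies the cardinality by at most $C^r$. A Bohr set is \emph{regular} if multiplying its radius by $1+t$ multiplies its cardinality by $1+O(r|t|)$ whenever $|t|\leq c/r$. Any Bohr set can be made regular by reducing its radius by a factor of at most $2$. We also need Sanders's local form of Chang's lemma \cite[Proposition 5.3]{ss}.

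\begin{proposition}[Chang--Sanders]\label{chang}
Let $B=\Bohr(\Gamma,\rho)$ be regular of rank $r$, let $\nu\in(0,1]$, and let $S\subseteq B$ satisfy $|S|\geq e^{-h}|B|$ with $h\geq1$. There are a set $\Lambda$ of $O(h)$ characters and a radius $\rho'\gg\rho\nu/(r^2h)$ such that $|\gamma(x)-1|\leq\nu$ whenever $x\in\Bohr(\Gamma\cup\Lambda,\rho')$ and $|\E_{y\in S}\gamma(y)|\geq1/2$.
\end{proposition}

\begin{definition}[Refinements]
For Bohr sets, write $B'\lhd B$ if $B'\subseteq B$ and $|B+B'|\leq e^\tau|B|$. An \emph{$(r,t)$-refinement} of a regular Bohr set $B$ is either $B$ itself, or a regular Bohr set $B'\lhd B$ whose rank exceeds that of $B$ by at most $r$ and whose radius is at least $e^{-t}$ times that of $B$.
\end{definition}

The relation $\lhd$ is transitive, and the parameters of successive refinements add. Every regular $B$ of rank at most $d^4$ has a $(0,O(\log d))$-refinement $B'\lhd B$.

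\begin{lemma}[Localisation]\label{loc}
Let $B''\lhd B'\lhd B$, and let $X,Y$ be labelled variables.
\begin{enumerate}
\item[(a)] $H(X+Y_{B'})-H(X)=\delta_{B'}(X\wedge Y)-\delta_{B'}(Y)$.
\item[(b)] $0\leq\delta_B(X+Y_{B'})-\big(\delta_B(X)+\delta_{B'}(Y)-\delta_{B'}(X\wedge Y)\big)\leq\tau$.
\item[(c)] $\delta_B((X+Y_{B'})^2)\leq\delta_B(X^2)+\delta_{B''}(Y^2)-\delta_{B''}(X^2\wedge Y^2)+3\tau$.
\item[(d)] Let $Z$ be symmetric. Put $S_N:=Z+Z_{B'}+\dots+Z_{B'}$, with $N$ terms in all, and define $S_N'$ likewise using $B''$. Then
\[ \delta_B(S_N+(S_N)_{B'})\leq\delta_B(S'_{2N})+3N\tau. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (a) equal $I(v;v+X\,|\,v+Y)$, where $v$ is uniform on $B'$. Part (b) follows, since \eqref{submod} gives
\begin{equation}\label{absorb}
H(X+B)\leq H(X+Y_{B'}+B)\leq H(X+B'+B)\leq H(X+B)+\tau.
\end{equation}

For (c) and (d) we use the following observation. Consider a channel whose output is $\mathcal O=L(u,v)+\xi$, together with labels. Here $L$ is an integer linear map, $v=(v_i)$ is a tuple of independent uniform elements of $B'$, and $\xi$ and the labels are independent of $(u,v)$. Let $a=(a_i)$ be independent of all these, with $a_i$ distributed as a sum of $n_i$ independent uniform elements of $B''$. Put $\mathcal O':=L(u,a)+\xi$. Since $\mathcal O'$ and $v-a$ determine $\mathcal O$,
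\[ I(u;\mathcal O)-I(u;\mathcal O')\leq I(u;v-a\,|\,\mathcal O')\leq I(a;v-a)\leq\sum_i\big(H(v_i-a_i)-H(v_i)\big). \]
By \eqref{submod} this is at most $\tau\sum_in_i$.

In (c), the output is $(u+v_i+X_i,\,v_i+Y_i)_{i=1,2}$. Replacing $v_1$ and $v_2$ by the same uniform element of $B''$ costs $2\tau$ and gives the channel $X^2+(Y^2)_{B''}$. Now apply (b).

In (d), with $i$ ranging over $1,\dots,N-1$, the output consists of
\[ u+Z+\sum_iw_i+v_0,\qquad w_i+Z_i',\qquad v_0+Z_0+\sum_iv_i,\qquad v_i+Z_i, \]
where $v_0,v_i,w_i$ are uniform on $B'$. Take independent uniform $a_0,a_i,b_i\in B''$. Replace $w_i$ by $b_i$, $v_i$ by $-a_i$, and $v_0$ by $a_0+\sum_ia_i$. This costs at most $3N\tau$, and as $Z$ is symmetric the resulting channel is $S'_{2N}$.
\end{proof}

Taking $Y$ uniform on $G$ in (b) gives
\begin{equation}\label{drop}
0\leq\delta_B(X+B')-\big(\delta_B(X)-\delta_{B'}(X)\big)\leq\tau\qquad(B'\lhd B).
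\end{equation}
In particular, a refinement increases $\delta_B(X)$ by at most $\tau$.

The next lemma is our only use of Fourier analysis. Square roots of probability densities are used for a similar purpose in \cite{prs}.

\begin{lemma}[Almost-periods give a Bohr set]\label{fourier}
Let $B=\Bohr(\Gamma,\rho)$ be regular of rank at most $d^4$, and let $1\leq h\leq d^4$. Let $Z,T$ be labelled variables, with $T$ taking values in $B$, such that
\[ H(T)\geq\log|B|-h,\qquad H(Z+T)-H(Z)\leq d^{-22}. \]
Then there is a regular Bohr set $B^*\subseteq B$, of rank at most $|\Gamma|+O(h)$ and radius at least $d^{-O(1)}\rho$, with $\delta_{B^*}(Z)=O(d^{-2})$.
\end{lemma}

\begin{proof}
We first replace $T$ by a set. By Markov's inequality we may fix the label of $T$ so that its law $\mu$ satisfies the two hypotheses with $3h$ and $3d^{-22}$. The positive part of $\log(|B|\mu)$ has $\mu$-mean at most $3h+1$, so $|B|\mu\leq e^{6h+2}$ on a set of measure at least $1/2$. Hence $\mu=\frac12\mu_1+\frac12\mu_2$ for probability measures $\mu_1,\mu_2$, where $\mu_1\leq1/M$ for a positive integer $M\geq e^{-O(h)}|B|$. Such a $\mu_1$ is an average of uniform measures on $M$-element subsets of $B$. The quantity $H(Z+T)-H(Z)$ is non-negative and concave in the law of $T$, so one of these subsets $S$ has $\delta_S(Z)\leq6d^{-22}$.

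Let $N:=\lceil d^{20}\rceil$, let $U$ be the sum of $N$ independent uniform elements of $S$, and let $p$ be its law. Put $\Omega:=\Bohr(\Gamma,(N+1)\rho)$, so that $\log(|\Omega|/|S|)\leq d^5$. By \eqref{submod},
\[ H(U+S)-H(U)\leq N^{-1}\log(|\Omega|/|S|)\leq d^{-15}. \]
The left-hand side is the mean over $y\in S$ of the Kullback--Leibler divergence of the law of $U+y$ from that of $U+S$. This divergence dominates the squared $\ell^2$ distance between the square roots of the two laws. So if $f:=\sqrt p$, the random unit vector $f(\cdot-y)$ has variance at most $d^{-15}$; that is,
\[ \|\E_{y\in S}f(\cdot-y)\|_2^2\geq1-d^{-15}. \]
By Parseval, all but $O(d^{-15})$ of the Fourier mass of $f$ lies on characters with $|\E_{y\in S}\gamma(y)|\geq1/2$. Let $B^*\subseteq B$ be a regular Bohr set obtained from Proposition \ref{chang} with $\nu=d^{-7}$. For $x\in B^*$ we have
\[ \|p(\cdot-x)-p\|_1\leq2\|f(\cdot-x)-f\|_2=O(d^{-7}). \]

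The laws of $U$ and $U+B^*$ can therefore be written as $(1-t)p_0+tp_1$ and $(1-t)p_0+tp_2$, where $0<t=O(d^{-7})$ and the $p_i$ are probability measures on $\Omega$. Since $p\leq1/|S|$ we have $H(p_1)\geq\log(t|S|)$, and thus
\[ H(U+B^*)-H(U)\leq t\log(|\Omega|/|S|)+O(t\log(1/t))=O(d^{-2}). \]
Finally, \eqref{submod} gives $\delta_{B^*}(Z)\leq H(Z+U+B^*)-H(Z)\leq N\delta_S(Z)+O(d^{-2})$, which is $O(d^{-2})$.
\end{proof}

\section{A smoothing lemma}\label{sec3}

The aim of this section is to show that, after a cheap refinement, a single addition reduces $\delta_B$ by any prescribed constant factor.

\begin{proposition}[Smoothing]\label{smooth}
Let $\kappa,\eta\in(0,1/10]$. Let $B$ be regular of rank at most $d^4/2$, let $d^{-1}\leq h\leq d^3$, and suppose that $\delta_B(X_1),\delta_B(X_2)\leq h$. Then $B$ has a $(d^\eta(h+1),d^\eta)$-refinement $B^*$ with $\delta_{B^*}(X_1+X_2)\leq\kappa h$.
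\end{proposition}

For $0<\beta\leq1$ put
\[ s_\beta(Z):=\delta_B(Z^2)-2^\beta\delta_B(Z). \]
This is negative when a second use of the channel $Z$ adds little information. Since $Z\preceq Z^2$, we always have $s_\beta(Z)\geq-\delta_B(Z)$. We first show that a negative value with $\beta$ small produces a Bohr set.

\begin{lemma}\label{growth}
Let $0<\beta\leq1/100$, let $B$ be regular of rank at most $d^4$, and suppose that $\delta_B(Z)\leq d^{7/2}$. Then $B$ has an $\big(O(d^{26\beta}(\delta_B(Z)+1)),O(\log^2d)\big)$-refinement $B^*\lhd B$ with
\[ \delta_B(Z+B^*)\geq-s_\beta(Z)-O(d^{-2}). \]
\end{lemma}

\begin{proof}
Choose $X\preceq Z$ with $s_\beta(X)\leq s_\beta(Z)$ and $s_\beta(X)\leq\tau+\inf_{X'\preceq Z}s_\beta(X')$. Take $J$ with $d^{26}\leq2^J<2d^{26}$, and successive $(0,O(\log d))$-refinements $B_J\lhd\dots\lhd B_0\lhd B$. Put $f_j(n):=\delta_{B_j}(X^n)$.

For $j<J$ and $n\geq0$, let $X':=X+(X^n)_{B_j}$. Lemma \ref{loc}(b),(c) give
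\begin{align*}
\delta_B(X')&\geq\delta_B(X)-\big(f_j(n+1)-f_j(n)\big),\\
\delta_B((X')^2)&\leq\delta_B(X^2)-\big(f_{j+1}(2n+2)-f_{j+1}(2n)\big)+3\tau.
\end{align*}
But $X'\preceq Z$, so $s_\beta(X')\geq s_\beta(X)-\tau$. It follows that
\[ f_{j+1}(2n+2)-f_{j+1}(2n)\leq2^\beta\big(f_j(n+1)-f_j(n)\big)+4\tau. \]
Summing over $0\leq n<2^j$ gives $f_{j+1}(2^{j+1})\leq2^\beta f_j(2^j)+2^{j+2}\tau$. Since $f_0(1)\leq\delta_B(Z)+\tau$, we obtain
\[ f_J(2^J)\leq h:=2d^{26\beta}(\delta_B(Z)+1)\leq d^4. \]
Now let $n:=2^J$ and $T:=(X^n)_{B_J}$. Then $H(T)=\log|B_J|-f_J(n)$. By Lemma \ref{loc}(a) and \eqref{wedge},
\[ H(X+T)-H(X)=f_J(n+1)-f_J(n)\leq f_J(n)/n\leq d^{-22}. \]
Lemma \ref{fourier} provides $B^*\subseteq B_J$ with $\delta_{B^*}(X)=O(d^{-2})$. By \eqref{dp} and \eqref{drop},
\[ \delta_B(Z+B^*)\geq\delta_B(X+B^*)\geq\delta_B(X)-O(d^{-2}), \]
and $\delta_B(X)\geq-s_\beta(X)\geq-s_\beta(Z)$.
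\end{proof}

The failure of Proposition \ref{smooth} only gives a negative value of $s_1$, so we need a way of reducing $\beta$. In the next three lemmas $B''\lhd B'\lhd B$ are given, and $\delta$ means $\delta_B$.

\begin{lemma}\label{calculus}
Suppose that $X^2\wedge Y^2\preceq U$ and $\delta(U+B'')+\tau\leq\zeta$. Then $\delta(X+Y_{B'})$ and $\delta(X+Y_{B''})$ are both equal to
\begin{equation}\label{A}
\delta(X)+\delta(Y)-\delta(X\wedge Y)+O(\zeta),
\end{equation}
and
\begin{equation}\label{B}
s_\beta(X+Y_{B'})+s_\beta(X\wedge Y)\leq s_\beta(X)+s_\beta(Y)+O(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
For any $V\preceq U$, \eqref{dp} and \eqref{drop} show that $\delta_B(V)$, $\delta_{B'}(V)$ and $\delta_{B''}(V)$ differ by $O(\zeta)$. Both claims now follow from Lemma \ref{loc}(b),(c).
\end{proof}

\begin{lemma}[Self-improvement]\label{improve}
For each $\beta\in(0,1)$ there are $n\geq1$ and $c\in(0,1)$, depending only on $\beta$, with the following property. Let $Z$ be symmetric, put $z:=\delta(Z)$, and suppose that
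\[ s_\beta(Z)\leq cz,\qquad\delta(Z^{4n}+B'')+\tau\leq cz. \]
Then some symmetric $Z'\preceq Z^n$ has $s_\beta(Z')\leq-cz$.
\end{lemma}

\begin{proof}
Define $\alpha>0$ by $2^{-\alpha}+2^\beta=2$. We claim that $\beta(1+\alpha)>\alpha$. With $x=1-\beta$, this says that $2^{-x}+2^{-1/x}<1$ for $0<x<1$. The left-hand side tends to $1$ at both endpoints. At $x=e^{-t}$ its derivative has the sign of $t-(\log2)\sinh t$. As $(\sinh t)/t$ increases from $1$ to $\infty$, the function first decreases and then increases on $(0,1)$, and the claim follows.

We may therefore choose powers of two $N,M\geq2$, with $N$ large and $M\asymp N^{1+\alpha}$, such that
\begin{equation}\label{MN}
M^\beta\geq N^\alpha+2^{1+\alpha}M/N+1.
\end{equation}
Put $n:=MN$ and suppose that the conclusion fails. We use $\approx$ and $\lesssim$ for equality and inequality up to an additive error $O_\beta(cz)$.

Consider expressions formed from at most $n$ copies of $Z$ by the operations $X\wedge Y$ and $X+Y_{B'}$. Each is symmetric and $\preceq Z^n$, so has $s_\beta>-cz$. By \eqref{B} and induction on the number of copies, each such expression $X$ has $s_\beta(X)\approx0$, that is,
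\begin{equation}\label{rigid}
\delta(X^2)\approx2^\beta\delta(X).
\end{equation}

Let $S_i,S_i'$ be as in Lemma \ref{loc}(d). By \eqref{A} we may exchange summands $Z_{B'}$ for $Z_{B''}$ one at a time, so $\delta(S_i)\approx\delta(S_i')$ for $i\leq N$. For $i\leq N/2$, it follows from \eqref{A}, \eqref{rigid} and Lemma \ref{loc}(d) that
\[ 2^{-\alpha}\delta(S_i)\approx2\delta(S_i)-\delta(S_i^2)\approx\delta(S_i+(S_i)_{B'})\lesssim\delta(S_{2i}). \]
Writing $y:=\delta(S_N)$, we deduce that $z\lesssim N^\alpha y$ and $\delta(S_{N/2})\lesssim2^\alpha y$. The sequence $H(S_i)$ is concave by \eqref{submod}, while $H(S_i+B)\approx H(Z+B)$ by \eqref{absorb}. Hence, using \eqref{A} again,
\[ \delta(S_N\wedge Z)-z\approx\delta(S_N)-\delta(S_{N+1})\lesssim\frac2N\,\delta(S_{N/2})\lesssim\frac{2^{1+\alpha}}N\,y. \]
Now \eqref{rigid} and \eqref{wedge} give
\[ M^\beta y\approx\delta(S_N^M)\leq\delta(S_N^M\wedge Z)\leq z+M\big(\delta(S_N\wedge Z)-z\big)\lesssim\Big(N^\alpha+\frac{2^{1+\alpha}M}N\Big)y. \]
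By \eqref{MN} we get $y\approx0$, and so $z=O_\beta(cz)$. Since $cz\geq\tau>0$, this is impossible for small $c$.
\end{proof}

\begin{lemma}\label{allbeta}
For all $\kappa,\beta\in(0,1]$ there are $m\geq1$ and $c>0$, depending only on $\kappa$ and $\beta$, with the following property. If $h>0$, $W$ is symmetric, and
\[ \delta(W)\leq2h,\qquad\delta(W+W)\geq\kappa h,\qquad\delta(W^m+B'')+\tau\leq ch, \]
then some symmetric $Z\preceq W^m$ has $s_\beta(Z)\leq-ch$.
\end{lemma}

\begin{proof}
Fix $\kappa$, and call $\beta$ \emph{good} if such $m,c$ exist. The value $1$ is good: with $m=4$, \eqref{unloc} and \eqref{A} give
\[ \kappa h\leq\delta(W+W_{B'})=-s_1(W)+O(ch). \]
Anything larger than a good value is good. So is anything slightly smaller, because $\delta(Z)\leq2mh$ when $Z\preceq W^m$. The good values therefore form an interval $(\beta_0,1]$.

Suppose that $\beta_0>0$, and let $n,c_0$ be given by Lemma \ref{improve} for $\beta_0$. Take a good $\beta$ with $2^\beta-2^{\beta_0}\leq c_0$, and let $m,c$ be its constants. We show that $\beta_0$ is good with constants $4nm$ and $c_0c$, which is a contradiction. Under the corresponding hypotheses there is a symmetric $Z\preceq W^m$ with $s_\beta(Z)\leq-ch$. Then $z:=\delta(Z)\geq ch$, $s_{\beta_0}(Z)\leq c_0z$, and $\delta(Z^{4n}+B'')+\tau\leq c_0z$. Lemma \ref{improve} gives a symmetric $Z'\preceq W^{nm}$ with $s_{\beta_0}(Z')\leq-c_0ch$, as required.
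\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $W$ be one of $\pm X_1,\pm X_2$ chosen uniformly at random, the choice being recorded in the label. Then $W$ is symmetric and $\delta_B(W)\leq h$. Let $m,c$ be given by Lemma \ref{allbeta} for $\kappa/16$ and $\beta:=\eta/100$.

Suppose that $B_1$ is a refinement of $B$, of rank at most $d^4$, for which $\delta_{B_1}(X_1+X_2)>\kappa h$. Then $\delta_{B_1}(W)\leq2h$ and $\delta_{B_1}(W+W)\geq\kappa h/16$. Take $(0,O(\log d))$-refinements $B''\lhd B'\lhd B_1$. Either $\delta_{B_1}(W^m+B'')>ch-\tau$, or Lemma \ref{allbeta} gives some $Z\preceq W^m$ to which we apply Lemma \ref{growth}. In both cases $B_1$ has an $(O_{\kappa,\eta}(d^{\eta/2}(h+1)),O(\log^2d))$-refinement $B_2\lhd B_1$ with $\delta_{B_1}(W^m+B_2)\geq ch-O(d^{-2})$. By \eqref{drop},
\[ \delta_{B_2}(W^m)\leq\delta_{B_1}(W^m)-ch/2. \]
Since $\delta_B(W^m)\leq mh$, this can happen at most $2m/c$ times in succession. The Bohr set at which the process stops has the required properties.
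\end{proof}

\begin{corollary}[Long sums]\label{long}
Let $0<\lambda\leq\eta\leq1/10$, and let $N$ be a power of two with $d^\lambda\leq N\leq d^\eta$. Let $B$ be regular of rank at most $d^3$, and suppose that $\delta_B(T_i)\leq h$ for $i=1,\dots,N$, where $1\leq h\leq d^3/2$. Then $B$ has a $(3d^{2\eta}h,d^{2\eta})$-refinement $B^*$ with $\delta_{B^*}(T_1+\dots+T_N)\leq1/d$.
\end{corollary}

\begin{proof}
Put $\kappa:=2^{-4/\lambda}/3$ and $h_j:=\max((3\kappa)^jh,1/d)$. We add the variables in pairs, in $\log_2N$ rounds. Suppose that after $j$ rounds every partial sum has $\delta$-value at most $h_j$ for the current Bohr set. By \eqref{drop} these values stay below $2h_j$ under further refinement. Apply Proposition \ref{smooth} to each pair in turn. At the end of the round every new sum has value at most $2\kappa h_j+\tau\leq h_{j+1}$. There are fewer than $N$ applications in all, and $h_{\log_2N}=1/d$.
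\end{proof}

\section{Proof of Theorem \ref{bohrthm}}\label{sec4}

Corollary \ref{long} needs an unbounded number of summands. The following inequality lets us create them from a single one.

\begin{lemma}[Resampling]\label{copy}
Let $(V_1,\omega_1),(V_2,\omega_2)$ be independent copies of a labelled variable $V$. Let $(V_1',V_2')$ be a conditionally independent copy of $(V_1,V_2)$ given $(\omega_1,\omega_2,V_1-V_2)$. If $Y$ is unlabelled and independent of all these, then
\[ H(Y+V_1-V_1')+H(Y+V_1\,|\,\omega_1,\omega_2,V_1-V_2)\leq2H(Y+V), \]
where the first entropy is unconditional.
\end{lemma}

\begin{proof}
Put $U:=Y+V_1-V_1'=Y+V_2-V_2'$ and $\xi_i:=(V_i',\omega_i)$. The variables $\xi_1,\xi_2$ are independent, so $I(U;\xi_1)+I(U;\xi_2)\leq I(U;\xi_1,\xi_2)$. In other words,
\[ H(U)+H(U|\xi_1,\xi_2)\leq H(U|\xi_1)+H(U|\xi_2). \]
The left-hand side is that of the lemma. As $U+V_i'=Y+V_i$, each term on the right is at most $H(Y+V_i|\omega_i)=H(Y+V)$.
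\end{proof}

\begin{proposition}[Increment]\label{increment}
Let $\eta\in(0,1/100]$, and let $B$ be regular of rank at most $d^3$. Let $X,Y$ be independent unlabelled variables, each of entropy at least $\log|G|-d$, and suppose that $\delta_B(X+Y)\geq b\geq1/100$. Then there are $g\geq d^{-2\eta}b$ and a $(d^{1+6\eta}g/b,\,d^{3\eta})$-refinement $B^*$ of $B$ with
\[ \delta_{B^*}(Y)\leq\delta_B(Y)-g. \]
\end{proposition}

\begin{proof}
Take $(0,O(\log d))$-refinements $B''\lhd B'\lhd B$. By an \emph{$N$-fold sum} we mean a labelled variable $V=T_1+\dots+T_N$, where the $T_i$ share one label and are conditionally independent given it. Its \emph{cost} is $\sum_i\delta_{B''}(T_i)$, and its \emph{gain} is $H(Y+B)-H(Y+V)$. Both are averages over the label, and the gain is at most $d$ for every value of the label.

We start with the $1$-fold sum $(-X)_{B'}$. By \eqref{absorb} and \eqref{unloc} its gain is at least $\delta_B(X+Y)-\tau\geq b/2$. As a channel it is $X\wedge B'$, so by \eqref{wedge} its cost is at most $d+\tau\leq2d$.

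Given an $N$-fold sum $V$, take independent copies $V_j=\sum_iT_{ij}$ with labels $\omega_j$, for $j=1,2$. Put
\[ \pi:=\big(\omega_1,\omega_2,(T_{i1}-T_{i2})_{i\leq N}\big). \]
Given $\pi$ the $T_{i1}$ are independent, and $T_{i1}$ with label $\pi$ is the channel $T_i^2$. So $V_1$ with label $\pi$ is an $N$-fold sum $V^{(1)}$, of at most twice the cost of $V$.

Next take a conditionally independent copy $(T'_{ij})$ of the whole array, given $(\omega_1,\omega_2,V_1-V_2)$, and define $V_1'$ and $\pi'$ from it. Each of $\pi,\pi'$ determines the data on which we conditioned. Thus, given $(\pi,\pi')$, the two arrays are independent, with the laws they have given $\pi$ and $\pi'$ respectively. So $V_1-V_1'$ with label $(\pi,\pi')$ is a $2N$-fold sum $V^{(2)}$, of at most four times the cost of $V$.

Conditioning does not increase entropy, so by Lemma \ref{copy} the gains of $V^{(1)}$ and $V^{(2)}$ add up to at least twice that of $V$. Put $\theta:=2-2^{1-\eta}\in(0,1)$. We can therefore always make one of two moves:
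\begin{enumerate}
\item keep $N$, multiplying the gain by at least $2^{1-\eta}$ and the cost by at most $2$;
\item double $N$, multiplying the gain by at least $\theta$ and the cost by at most $4$.
\end{enumerate}
Let $L$ be the largest integer with $(4/\theta)^L\leq d^\eta$, and continue until $L$ moves of the second kind have been made. Since the gain never exceeds $d$, the number $a$ of moves of the first kind satisfies $2^{(1-\eta)a}\theta^Lb/2\leq d$. So the process terminates, and $2^a\leq d^2$.

We now have an $N$-fold sum, where $N=2^L$ lies in $[d^\lambda,d^\eta]$ for some $\lambda=\lambda(\eta)>0$. Its gain is at least $g_0:=2^{(1-\eta)a}\theta^Lb/2$ and its cost is at most $c_0:=2^a4^L\cdot2d$. Note that
\[ g_0\geq d^{-\eta}b/2,\qquad c_0/g_0\leq4d^{1+3\eta}/b. \]
By averaging, we can fix the label so that the gain $g_1$ and cost $c_1$ satisfy $g_1\geq g_0/2+c_1g_0/(2c_0)$. This leaves a sum $V$ of $N$ independent unlabelled variables with
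\[ g_1\geq d^{-\eta}b/4,\qquad c_1\leq h:=8d^{1+3\eta}g_1/b, \]
and $1\leq h\leq d^3/2$. Corollary \ref{long} gives a $(3d^{2\eta}h,d^{2\eta})$-refinement $B^*$ of $B''$ with $\delta_{B^*}(V)\leq1/d$. By \eqref{submod},
\[ H(Y+B^*)\leq H(Y+V+B^*)\leq H(Y+V)+1/d=H(Y+B)-g_1+1/d. \]
The proposition follows with $g:=g_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bohrthm}]
Let $\eta:=\min(\varepsilon,1)/100$. Let $X$ be uniform on $A$, and let $Y_i$ be the sum of $i$ independent copies of $X$. Put $R:=(100d)^{1/(k-1)}$ and $b_i:=d/R^{i-1}$, so that $b_k=1/100$. We begin with $B=G$, regarded as a Bohr set of rank and radius $1$. Then $\delta_B(Y_1)\leq b_1$.

Suppose that $\delta_B(Y_i)\leq b_i$, where $i<k$. For as long as $\delta_B(Y_{i+1})>b_{i+1}$, refine $B$ by Proposition \ref{increment} with $Y=Y_i$ and $b=b_{i+1}$. The numbers $g$ which arise have sum at most $b_i$. So there are at most $d^{2\eta}R$ steps, and together they form a $(d^{1+6\eta}R,d^{5\eta}R)$-refinement. All the ranks stay below $d^3$. After treating $i=1,\dots,k-1$ we have a $(kd^{1+6\eta}R,kd^{5\eta}R)$-refinement $B$ of $G$ with $\delta_B(Y_k)\leq1/100$.

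Let $p$ be the law of $Y_k$. The number $\delta_B(Y_k)$ is the mean over $y\in B$ of the divergence of $p(\cdot-y)$ from the law of $Y_k+B$. By the inequalities of Markov and Pinsker, these two laws are within $0.3$ in $\ell^1$ for all $y$ in a set $E\subseteq B$ with $|E|\geq\frac34|B|$. Let $B'\lhd B$ be a $(0,O(\log d))$-refinement. For $x\in B'$ the sets $E$ and $E+x$ both lie in $B+B'$, so they intersect. Therefore
\begin{equation}\label{ap}
\|p(\cdot-x)-p\|_1\leq0.6\qquad\text{for all }x\in B'.
\end{equation}
As $p$ is supported on $kA$, this forces $B'\subseteq kA-kA$. The rank and radius of $B'$ are as claimed.
\end{proof}

\begin{example}\label{sharp-ex}
The proof of \eqref{ap} used only that $H(X)\geq\log|G|-d$, and in this generality the exponent $k/(k-1)$ is best possible. Let $X\in\F_2^n$ have independent coordinates with $\E(-1)^{X_i}=a$, where $na^{2k}=100$. We may take $d=na^2$, so that $n\asymp d^{k/(k-1)}$. A Bohr set of rank at most $n/2$ contains a vector $x$ with at least $n/2$ non-zero coordinates. For this $x$,
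\[ \sum_y\sqrt{p(y)p(y-x)}\leq(1-a^{2k})^{n/4}\leq e^{-25}, \]
so \eqref{ap} fails. See \cite{hkl} for a related barrier.
\end{example}

\begin{corollary}[Bogolyubov--Ruzsa lemma]\label{br}
Let $k\geq2$ and $\varepsilon>0$. Let $A$ be a finite non-empty subset of a torsion-free abelian group with $\sigma[A]\leq K$. Then $kA-kA$ contains a proper progression $Q$ with
\[ \dim Q\leq C_{k,\varepsilon}(\log2K)^{\frac k{k-1}+\varepsilon},\qquad|Q|\geq\exp\big(-C_{k,\varepsilon}(\log2K)^{\frac{k+1}{k-1}+\varepsilon}\big)|A|. \]
\end{corollary}

\begin{proof}
This is Ruzsa's deduction \cite{ruzsa}. Put $s:=4k$. After a Freiman $s$-isomorphism we may assume that $A\subseteq\Z$. By the Pl\"unnecke--Ruzsa inequality there is a prime $p$ with $2s|sA-sA|<p\leq4sK^{2s}|A|$. By Ruzsa's modelling lemma, some $A'\subseteq A$ with $|A'|\geq|A|/s$ is Freiman $s$-isomorphic to a set $A''\subseteq\Z/p\Z$. Apply Theorem \ref{bohrthm} to $A''$, with $d=O_{k,\varepsilon}(\log2K)$ and with $\varepsilon/3$ in place of $\varepsilon$. A Bohr set of rank $r$ and radius $\rho\leq1$ in $\Z/p\Z$ contains a proper progression of dimension at most $r$ and size at least $(c\rho/r)^rp$. The induced Freiman $2$-isomorphism from $kA''-kA''$ to $kA'-kA'$ carries this progression to the required $Q$.
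\end{proof}

\section{A weighted doubling lemma}\label{sec5}

It remains to find the progression $P$. As in \cite{gt}, we use a lower bound for sumsets in a box. We need it for functions rather than sets, in the spirit of \cite{mrsz}. For finitely supported non-negative functions on an abelian group, put
\[ M(f,g):=\sum_z\max_{x+y=z}\sqrt{f(x)g(y)}. \]

\begin{lemma}[Weighted doubling in boxes]\label{box}
Let $f,g\geq0$ be supported on $[L_1]\times\dots\times[L_t]$, where $L_1\geq\dots\geq L_t$, and put $L_i:=1$ for $i>t$. For each $l\geq0$ there are sets $E,E'$, each of cardinality at most $2^tL_1\cdots L_l$, such that
\[ M(f,g)\geq2^{l+1}\Big(\sum_{x\notin E}f(x)\sum_{y\notin E'}g(y)\Big)^{1/2}. \]
\end{lemma}

\begin{proof}
First let $f,g$ be functions on $\Z$ with maxima $a,b>0$. Apply the bound $|U+V|\geq|U|+|V|-1$ to $U=\{f>sa\}$ and $V=\{g>sb\}$, and integrate over $s\in(0,1)$. This gives
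\[ M(f,g)\geq\sqrt{ab}\Big(\frac{\sum f}a+\frac{\sum g}b-1\Big)\geq\Big(2\sum f-a\Big)^{1/2}\Big(2\sum g-b\Big)^{1/2}. \]
In general let $\mathcal Tf(x'):=2\sum_nf(x',n)-\max_nf(x',n)$. Applying the above to pairs of parallel lines gives $M(f,g)\geq M(\mathcal Tf,\mathcal Tg)$, and hence $M(f,g)\geq(\mathcal T^tf\cdot\mathcal T^tg)^{1/2}$.

Choose a maximising point on each line at each stage. This gives functions $n_i(x_1,\dots,x_{i-1})$ such that
\[ \mathcal T^tf=\sum_x2^{|J(x)|}f(x),\qquad J(x):=\{i:x_i\neq n_i(x_1,\dots,x_{i-1})\}. \]
A point $x$ is determined by $J(x)$ and $(x_i)_{i\in J(x)}$. So the set $E$ of points of the box with $|J(x)|\leq l$ has at most $2^tL_1\cdots L_l$ elements. Define $E'$ from $g$ in the same way.
\end{proof}

To move into a box we use the rank reduction of Bilu \cite{bilu}.

\begin{lemma}\label{lift}
Let $R=\{\sum_{i\leq r}n_ix_i:|n_i|\leq N_i\}$ be a progression in a torsion-free group. There are $t\leq r$, a homomorphism $\phi$ on $\Z^t$, and a set $S\subseteq\Z^t$, such that $\phi$ is a Freiman $2$-isomorphism from $S$ onto a set containing $R$. Moreover $S$ lies in a box of cardinality at most $(r+2)^{O(r)}\size(R)$.
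\end{lemma}

\begin{proof}
We may assume that every $N_i\geq1$. Then $R=\phi(\mathcal B\cap\Z^r)$, where $\mathcal B=\prod_i[-N_i,N_i]$. Suppose that $4\mathcal B$ contains a non-zero $v\in\ker\phi$. As the group is torsion-free we may take $v$ primitive. Replace the body and the lattice by their projections along $v$. The volume, normalised by the lattice, grows by a factor of at most $2r$, since $\mathcal B$ contains $\pm v/4$. Repeating this, we reach a symmetric convex body $\mathcal B\subseteq\R^t$ such that $S:=\mathcal B\cap\Z^t$ spans $\R^t$, $R\subseteq\phi(S)$, and $\phi$ is injective on $S+S$.

Apply Minkowski's second theorem and Mahler's basis theorem \cite[Section 3.5]{tv} to the polar body $\mathcal B^\circ$, and use Mahler's inequality $\vol(\mathcal B)\vol(\mathcal B^\circ)\geq4^t/t!^2$. We obtain a basis $\ell_1,\dots,\ell_t$ of the dual lattice with $\prod_i\max_{\mathcal B}|\ell_i|\leq(t+2)^{O(t)}\vol(\mathcal B)$. Each factor is at least $1$, because $S$ spans. In the coordinates $\ell_i$, the set $S$ lies in a box of the required cardinality.
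\end{proof}

The next proposition combines these lemmas with the minimisation argument of \cite{raghavan} and the covering argument of \cite{chang}.

\begin{proposition}[Reducing the dimension]\label{reduce}
Let $A$ lie in a torsion-free abelian group, with $\sigma[A]\leq K$. Let $\varepsilon\in(0,1]$ and $D\geq\max(2,\log K)$. Suppose that $A$ is covered by $e^D$ translates of a progression $Q$ of dimension at most $D$ and size at most $e^D|A|$. Then $A$ is covered by $\exp(O_\varepsilon(D\log^2D))$ translates of a progression of dimension at most $l:=\lfloor\log_2K+\varepsilon\rfloor$ and size at most $|A|$.
\end{proposition}

\begin{proof}
Let $j$ be the least positive integer with $n:=2^j\geq C_0jD/\varepsilon$, where $C_0$ is a large absolute constant. Thus $n=O_\varepsilon(D\log D)$. Put $q:=1+1/j$ and $M_q(\mu,\nu):=M(\mu^q,\nu^q)$. Choose probability measures $\mu,\nu$ on $A$ minimising $M_q(\mu,\nu)$. Comparison with the uniform measure gives
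\begin{equation}\label{Mq}
M_q(\mu,\nu)\leq K|A|^{1-q}.
\end{equation}

\emph{Step 1: slow growth.} Let $\mu',\nu'$ be finitely supported probability measures. Write $\mu(x)\mu'(s-x)=(\mu*\mu')(s)\mu_s(x)$, where $\mu_s$ is a probability measure on $A$, and define $\nu_t$ similarly. The functional $M_q$ is multiplicative on tensor products and invariant under the change of variables $(x,x')\mapsto(x,x+x')$. Hence
\[ M_q(\mu,\nu)M_q(\mu',\nu')\geq\sum_z\max_{s+t=z}\big((\mu*\mu')(s)\,(\nu*\nu')(t)\big)^{q/2}M_q(\mu_s,\nu_t). \]
By minimality, $M_q(\mu*\mu',\nu*\nu')\leq M_q(\mu',\nu')$. So \eqref{Mq} also holds for $(\mu^{*i},\nu^{*i})$, for every $i\geq1$.

Let $X_i,Y_i$ be independent with these laws. Put $Z_i:=X_i+Y_i$ and $e_i:=H(X_i)+H(Y_i)-2\log|A|$. By Jensen's inequality, $\log M_q(\mu^{*i},\nu^{*i})$ is at least $H(Z_i)-\frac q2(H(X_i)+H(Y_i))$. Therefore
\begin{equation}\label{ei}
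\tfrac12e_i\leq H(Z_i)-\log|A|\leq\log K+\tfrac q2e_i.
\end{equation}
In particular $-2j\log K\leq e_1\leq0$. By \eqref{submod} we have $H(X_{2i})\leq2H(Z_i)-H(Y_i)$, and likewise with $X$ and $Y$ exchanged. So $e_{2i}\leq(1+2/j)e_i+4\log K$, which gives $e_n\leq30j\log K$. By \eqref{ei}, $H(Z_n)-H(Z_1)=O(jD)$. Since $|Q+A+A|\leq e^{O(D)}|Q|$, we conclude from \eqref{submod} that
\begin{equation}\label{QZ}
H(Q+Z_n)\leq H(Q+Z_1)+H(Z_n)-H(Z_1)\leq\log|Q|+O(jD).
\end{equation}

\emph{Step 2: one progression contains most of the mass.} Let $z_i,z_i'$, for $1\leq i\leq n$, be independent copies of $Z_1$. Put $w_i:=z_i-z_i'$ and $Q_i:=Q+\{0,w_1\}+\dots+\{0,w_i\}$. Let $U_i$ be a uniform element of $Q$ plus a uniformly random subset sum of $w_1,\dots,w_i$, labelled by all the $z_a,z_a'$. If the labels are forgotten, $U_n+\sum_az_a'$ has the law of $Q+Z_n$. So $H(U_n)\leq H(Q+Z_n)$.

For fixed labels, the entropy never decreases from $U_i$ to $U_{i+1}$, and it increases by $\log2$ if $w_{i+1}\notin Q_i-Q_i$. By \eqref{QZ}, we can fix $i<n$ and $w_1,\dots,w_i$ so that $w_{i+1}$ lies outside $R:=Q_i-Q_i$ with probability $O(jD/n)\leq\varepsilon/8$. Now $w_{i+1}$ has independent summands with laws $\mu$ and $\nu$. So some translate of $R$ has $\mu$-measure at least $1-\varepsilon/8$, and the same holds for $\nu$.

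\emph{Step 3: the box.} Apply Lemma \ref{lift} to $R$. We obtain a box with sides $L_1\geq\dots\geq L_t$, where $t\leq D+n$ and
\begin{equation}\label{upper}
L_1\cdots L_t\leq\exp(O_\varepsilon(D\log^2D))|A|.
\end{equation}
Restrict $\mu$ and $\nu$ to the two translates of $R$, and transfer them to measures $\mu_1,\nu_1$ on the box. This does not increase $M_q$. Apply Lemma \ref{box} to $\mu_1^q$ and $\nu_1^q$, whose supports have at most $|A|$ points. By H\"older's inequality and \eqref{Mq},
\[ 2^{l+1}\big(\mu_1(E^c)\,\nu_1((E')^c)\big)^{q/2}\leq K. \]
Since $K\leq2^{l+1-\varepsilon}$ and $q\leq2$, we may assume by symmetry that $\mu_1(E^c)\leq2^{-\varepsilon/2}\leq1-\varepsilon/4$. Thus $\mu$ gives mass at least $\varepsilon/8$ to a set of at most $|E|$ points. On the other hand $H(X_1)\geq\log|A|-2j\log K$, so $\frac\varepsilon8\log(|A|/|E|)\leq2j\log K+\log2$. It follows that
\begin{equation}\label{lower}
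L_1\cdots L_l\geq2^{-t}|E|\geq\exp(-O_\varepsilon(D\log D))|A|.
\end{equation}
Halve sides of $[L_1]\times\dots\times[L_l]$, rounding up, until it has at most $|A|$ points. By \eqref{upper} and \eqref{lower}, the whole box is covered by $\exp(O_\varepsilon(D\log^2D))$ translates of the result. Finally apply $\phi$, and recall that $A$ is covered by $e^D$ translates of $R$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

If $Q\subseteq kA-kA$ is a progression, then $|A+Q|\leq K^{2k+1}|A|$ by the Pl\"unnecke--Ruzsa inequality. Also $Q-Q$ is covered by $2^{\dim Q}$ translates of $Q$. By Ruzsa's covering lemma \cite[Chapter 2]{tv}, $A$ is therefore covered by at most
\begin{equation}\label{cover}
2^{\dim Q}K^{2k+1}|A|/|Q|
\end{equation}
translates of $Q$.

Put $\eta:=\varepsilon/10$, and let implied constants depend on $k$ and $\varepsilon$. First apply Corollary \ref{br} and \eqref{cover} with a number of summands which is large in terms of $\eta$. This verifies the hypothesis of Proposition \ref{reduce} with $D=O(\log^{1+\eta}2K)$. We obtain a progression
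\[ P=x_0+[L_1]\cdot x_1+\dots+[L_l]\cdot x_l, \]
with $l\leq\lfloor\log_2K+\varepsilon\rfloor$ and $\size(P)\leq|A|$, such that $\exp(O(\log^{1+2\eta}2K))$ translates of $P$ cover $A$. Translate $P$ so that it contains every $\sum_in_ix_i$ with $|n_i|\leq(L_i-1)/2$.

Let $P'$ have the same generators, and side lengths $\lceil L_i/2k\rceil$. Then $kP'-kP'\subseteq P$, and $(2k)^l$ translates of $P'$ cover $P$. So some translate of $P'$ meets $A$ in a set $A'$ with
\[ |A'|\geq\exp(-O(\log^{1+2\eta}2K))|A|. \]
In particular $\log2\sigma[A']=O(\log^{1+2\eta}2K)$. Now apply Corollary \ref{br} to $A'$, with parameters $k$ and $\eta$. It gives a proper progression
\[ Q\subseteq kA'-kA'\subseteq P\cap(kA-kA). \]
Since $(1+2\eta)(a+\eta)\leq a+\varepsilon$ for $a\leq3$, we have
\[ \dim Q=O\big((\log2K)^{\frac k{k-1}+\varepsilon}\big),\qquad|Q|\geq\exp\big(-O((\log2K)^{\frac{k+1}{k-1}+\varepsilon})\big)|A|. \]
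The theorem now follows from \eqref{cover}. \qed

\begin{thebibliography}{99}

\bibitem{arikan} E. Ar{\i}kan, \emph{Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels}, IEEE Trans. Inform. Theory \textbf{55} (2009), 3051--3073.

\bibitem{bilu} Y. Bilu, \emph{Structure of sets with small sumset}, Ast\'erisque \textbf{258} (1999), 77--108.

\bibitem{chang} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002), 399--419.

\bibitem{cs} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{fei} Y. Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354.

\bibitem{freiman} G. A. Freiman, \emph{Foundations of a structural theory of set addition}, Amer. Math. Soc., 1973.

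\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem{gt} B. Green and T. Tao, \emph{Compressions, convex geometry and the Freiman--Bilu theorem}, Q. J. Math. \textbf{57} (2006), 495--504.

\bibitem{vhk} P. van Hintum and P. Keevash, \emph{Locality in sumsets}, arXiv:2304.01189.

\bibitem{hkl} K. Hosseini, Z. Kelley and S. Lovett, \emph{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.

\bibitem{lr} S. Lovett and O. Regev, \emph{A counterexample to a strong variant of the Polynomial Freiman--Ruzsa conjecture in Euclidean space}, Discrete Anal. (2017), arXiv:1612.03332.

\bibitem{mrsz} D. Matolcsi, I. Z. Ruzsa, G. Shakan and D. Zhelezov, \emph{An analytic approach to cardinalities of sumsets}, arXiv:2003.04075.

\bibitem{prs} J. Polcyn, C. Reiher and T. Schoen, \emph{The last Schoen theorem}, arXiv:2612.02101.

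\bibitem{raghavan} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.

\bibitem{ruzsa} I. Z. Ruzsa, \emph{Generalized arithmetical progressions and sumsets}, Acta Math. Hungar. \textbf{65} (1994), 379--388.

\bibitem{sanders} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{ss} T. Schoen and O. Sisask, \emph{Roth's theorem for four variables and additive structures in sums of sparse sets}, Forum Math. Sigma \textbf{4} (2016), e5.

\bibitem{tv} T. Tao and V. H. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
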